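\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\newtheorem{ese}[teo]{Example}
\newcommand\R{\mathbb R}
\newcommand\e{\varepsilon}
\newcommand\X{\mathcal X}
\newcommand\pa{\partial}
\newcommand\db{\bar\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Critical points of eigenfunctions and nodal solutions]
{On the number of critical points of eigenfunctions and nodal solutions in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem
\[
-\Delta u=\lambda|u|^{p-1}u\ \text{ in }M,\qquad u=0\ \text{ on }\pa M,
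\]
where $M$ is a smooth bounded planar domain or a compact oriented Riemannian surface, without rotational symmetry. For $p=1$ we prove that every eigenfunction has at least $c\sqrt\lambda$ local extrema. The rate is optimal. This answers Yau's question on the growth of the number of critical points for all such surfaces, in particular for all surfaces of negative Euler characteristic. For $p>1$ we prove that a bound on the number of local extrema implies a bound on the solution. The proofs apply the Poincar\'e--Hopf formula on the superlevel sets of the energy density.
\end{abstract}

\maketitle

\section{Introduction and main results}

How many critical points does a solution of $-\Delta u=f(u)$ have? We study this old question for
\begin{equation}\label{eq}
\begin{cases}
-\Delta u=\lambda|u|^{p-1}u&\text{in }M,\\
u=0&\text{on }\pa M,
\end{cases}
\end{equation}
where $\lambda>0$, $p\ge1$, and $u\not\equiv0$ is real and may change sign. Here $(M,g)$ is a smooth compact connected oriented surface whose boundary is smooth and possibly empty. The basic example is the closure of a smooth bounded planar domain, with any number of holes.

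The standard link between critical points and topology is the following.

\medskip
\noindent\textbf{Theorem A} (Poincar\'e--Hopf). \emph{If a vector field on $M$ has finitely many zeros and is transversal to $\pa M$, then the sum of its indices is the Euler characteristic $\chi(M)$.}
\medskip

Grossi and Luo \cite{GL} combined degree theory with asymptotic expansions to count the critical points of positive solutions in a domain with a small hole. For instance, the first eigenfunction of $B(0,1)\setminus B(x_0,\e)$ has exactly two critical points if $x_0\neq0$ and $\e$ is small. By itself Theorem A gives only a signed count, in which extrema and saddles cancel, and so it does not see the oscillations of higher eigenfunctions. For these, Yau \cite{Y} raised the question
\begin{equation}\label{Q}
\text{\emph{must the number of critical points grow with the eigenvalue?}}
\end{equation}
The results closest to ours are the following; see also the survey \cite{Ma}.
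\begin{itemize}
\item Exact counts are known at low energy in convex planar domains. There is one critical point for the first eigenfunction \cite{BL}, for semi-stable solutions when the boundary has positive curvature \cite{CC}, and for positive solutions of \eqref{eq} with $p>1$ \cite{BCDT,CLPZZ}. The second eigenfunction has two if the domain is sufficiently elongated \cite{DG}.
\item The answer to \eqref{Q} can be negative. Jakobson and Nadirashvili \cite{JN} constructed a metric on the torus with a sequence of eigenfunctions, $\lambda\to\infty$, having a bounded number of critical points. There is no general upper bound either \cite{BLS}.
\item Every nodal domain contains an extremum, but there may be only two nodal domains for arbitrarily large $\lambda$ (Stern, Lewy; see \cite{Le}). Growth of the nodal count has been proved under arithmetic or dynamical hypotheses, see for example \cite{GRS,JZ}.
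\end{itemize}
To our knowledge, \eqref{Q} has remained open for general planar domains, for hyperbolic surfaces and for generic metrics. We show that it can fail only in the presence of a continuous symmetry.

We call $M$ \emph{rotationally symmetric} if it carries a nonzero Killing field tangent to $\pa M$, that is, if its isometry group is infinite. The zeros of such a field are interior and have index one. Applying Theorem A to the field rotated by a right angle, we get
\begin{equation}\label{chi}
M\text{ rotationally symmetric}\quad\Longrightarrow\quad\chi(M)\ge0 .
\end{equation}
The only rotationally symmetric planar domains are discs and concentric annuli.

Let $N(u)\in[1,\infty]$ be the number of interior local maximum and minimum points of $u$, and set
\[
\X(u)=\sup\big\{\chi(\{|u|\ge m\}):\ m>0,\ \pm m\text{ are regular values of }u\big\}\ge0 .
\]
Each component of $\{|u|\ge m\}$ has Euler characteristic at most one and contains a local extremum. Hence $N(u)\ge\X(u)$. Our main result is the following.

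\begin{teo}\label{T1}
Suppose that $M$ is not rotationally symmetric. There are $c,C>0$, depending only on $M$, such that every eigenfunction, that is, every solution of \eqref{eq} with $p=1$, satisfies
\begin{equation}\label{main}
\X(u)\ge c\sqrt\lambda-C\qquad\text{and}\qquad N(u)\ge c\sqrt\lambda .
\end{equation}
\end{teo}

\begin{rem}
Nothing is assumed on the geodesic flow or on the multiplicity of $\lambda$, and no subsequence is discarded. The rate $\sqrt\lambda$ is attained in every noncircular ellipse (Example \ref{ex1}). The first inequality in \eqref{main} fails on every rotationally symmetric surface (Example \ref{ex2}), so it characterizes the absence of symmetry. The second fails on the torus of \cite{JN}.
\end{rem}

\begin{cor}\label{C1}
The bound $N(u)\ge c\sqrt\lambda$ holds for all eigenfunctions
\begin{enumerate}
\item on every compact connected surface with $\chi(M)<0$, orientable or not, with any metric;
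\item on every smooth bounded planar domain other than a concentric annulus.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), use \eqref{chi} and Theorem \ref{T1}, passing to the orientable double cover if necessary. For (2), only the unit disc remains. Bessel functions of different nonnegative integer orders have no common positive zero \cite[\S15.28]{W}. So every eigenfunction is a multiple of some $J_m(j_{m,l}r)\cos(m\vartheta-\vartheta_0)$. It has $l\max\{2m,1\}$ nodal domains, while $\sqrt\lambda=j_{m,l}\le C(m+l)$.
\end{proof}

In particular, Corollary \ref{C1} covers all the perforated planar domains of \cite{GL} except the concentric annulus, for holes of any size. Next we turn to the superlinear problem.

\begin{teo}\label{T2}
Suppose that $M$ is not rotationally symmetric, $p>1$ and $\lambda=1$. For every $N_0$ there is $C=C(M,p,N_0)$ such that every solution of \eqref{eq} with $\X(u)\le N_0$ satisfies $\|u\|_\infty\le C$. In particular, this holds for all solutions with at most $N_0$ local extrema.
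\end{teo}

In a bounded domain this problem has an unbounded sequence of solutions \cite{AR}. By Theorem \ref{T2}, if the domain is not rotationally symmetric, the number of local extrema tends to infinity whenever $\|u\|_\infty$ does. Bahri and Lions \cite{BaL} proved the analogous statement for the Morse index.

\begin{rem}
We outline the proof for $p=1$. Put $P=u^2+|\nabla u|^2/\lambda$. Along a level line of $P$ the vector $\nabla u$ always turns in the same sense. The Poincar\'e--Hopf formula on $\{P\ge t\}$ therefore bounds its \emph{total} turning by $2\pi\X(u)+C$. Crossing a crest of $u$ costs about half a turn, and crests are about $\lambda^{-1/2}$ apart. So if $\X(u)=o(\sqrt\lambda)$, the level lines of $P$ have to follow those of $u$.

This yields a family of approximate conservation laws. After a normalization, they imply that $P$ is bounded below off a small set, and then that $\pm P^{-1}\nabla u/|\nabla u|$ converges to a holomorphic vector field. Rotated by a right angle, the limit is a Killing field.

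Several tools are borrowed. The function $P$ is classical \cite{Sp}, and the quantity $G^2$ below is the one in the inequality of Sternberg and Zumbrun \cite{SZ}. Our use of conservation laws is modelled on the entropy method for the eikonal equation \cite{JK,DKMO,JOP}. Section \ref{s4} combines De Giorgi's iteration with a div--curl estimate for positive tensors, in the spirit of \cite{Ta,Se}.
\end{rem}

Section \ref{s2} contains the turning formula and Section \ref{s3} the conservation laws. In Section \ref{s4} we bound $P$ from below, and in Section \ref{s5} we pass to the limit. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{s6}. Section \ref{s7} discusses their sharpness.

\section{Properties of the function $P$}\label{s2}

Let $u$ solve \eqref{eq}. Then $u\in C^3(M)$, and $u\ne0$ almost everywhere by unique continuation. Where $u\neq0$ we have $\Delta u\ne0$, so there the critical set is locally contained in a curve. Thus $\nabla u\ne0$ almost everywhere. Set
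\[
k=\sqrt\lambda,\qquad\beta=\frac2{p+1},\qquad\mu=1+\beta,\qquad\rho=\frac{|\nabla u|}k,\qquad P=\rho^2+\beta|u|^{p+1}.
\]
We identify vectors and one-forms. We write $J$ for the rotation by $\pi/2$, $K$ for the Gauss curvature, $\kappa$ for geodesic curvature, $\nu$ for the outer normal of $\pa M$, and $|E|$ for the area of a set $E$. Where $\nabla u\neq0$, define
\[
n=\frac{\nabla u}{|\nabla u|},\qquad\tau=Jn,\qquad\omega(Y)=\langle\nabla_Yn,\tau\rangle=\frac{D^2u(Y,\tau)}{|\nabla u|},\qquad G=\rho|\omega|=\frac{|D^2u(\tau,\cdot)|}{k}.
\]
The connection form $\omega$ measures the turning of $\nabla u$ and satisfies $d\omega=-K\,dA$. The tensor $\rho^2\tau\otimes\tau=k^{-2}(|\nabla u|^2g-du\otimes du)$ is of class $C^2$ on all of $M$. Finally, let
\[
Q=k^{-2}\big(du\otimes du-\beta u\,D^2u\big).
\]

\begin{lemma}
We have $\tr Q=P$ and
\begin{gather}
\nabla P=2k^{-2}(D^2u-\Delta u\,g)\nabla u=2\rho^2J\omega,\label{gradP}\\
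\dv(2\rho^2\tau\otimes\tau)=\nabla P,\label{stress}\\
\dv\big(Q-\tfrac12Pg\big)=-\tfrac\beta2\nabla P-\beta k^{-2}Ku\nabla u,\label{divQ}\\
|Q-P\,n\otimes n|\le C|u|G/k.\label{Qn}
\end{gather}
\end{lemma}

\begin{proof}
The trace and the first equality in \eqref{gradP} follow from the equation. Taking components gives $\pa_nP=-2\rho^2\omega(\tau)$ and $\pa_\tau P=2\rho^2\omega(n)$, which is the second equality. Next, $\dv(|\nabla u|^2g-du\otimes du)=(D^2u-\Delta u\,g)\nabla u$, which gives \eqref{stress}.

Since $\dv D^2u=\nabla\Delta u+K\nabla u$ and $u\nabla\Delta u=p\,\Delta u\nabla u$, we have
\[
k^2\dv Q=(1-\beta)D^2u\,\nabla u+(1-\beta p)\Delta u\nabla u-\beta Ku\nabla u .
\]
As $1-\beta p=-(1-\beta)$, \eqref{divQ} follows from \eqref{gradP}. Finally $|Q(\tau,\cdot)|=\beta|u|G/k$ and $Q(n,n)-P=-Q(\tau,\tau)$, which gives \eqref{Qn}.
\end{proof}

Call $t>0$ \emph{regular} if it is a regular value of $P$ and of $P|_{\pa M}$. Since $P\in C^2$, almost every $t$ is regular. For such $t$ the set $\Gamma_t=\{P=t\}$ is a finite union of closed curves and of arcs ending on $\pa M$. By \eqref{gradP} it contains no critical point of $u$. We orient $\Gamma_t$ as the boundary of $\{P\ge t\}$. By \eqref{gradP} again, its unit tangent is
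\begin{equation}\label{tan}
\gamma'=-\frac{J\nabla P}{|\nabla P|}=\frac{\omega}{|\omega|}.
\end{equation}

\begin{prop}
Let $t$ be regular and let $\beta m^{p+1}=t$. Then $\pm m$ are regular values of $u$, and
\begin{equation}\label{PH}
\int_{\Gamma_t}|\omega|\,ds=2\pi\chi(\{|u|\ge m\})-\int_{\{P\ge t\}}K-\int_{\pa M\cap\{P\ge t\}}\kappa .
\end{equation}
\end{prop}

\begin{proof}
Put $D=\{P\ge t\}$ and $U=\{|u|\ge m\}$. A critical point of $u$ in $D$ has $\beta|u|^{p+1}=P>t$, hence $|u|>m$. So $\pm m$ are regular values, $U$ lies in $\{P>t\}\setminus\pa M$, and $\omega$ is defined on the closure of $D\setminus U$.

Along $\pa U$ and $\pa M\cap D$ the field $n$ is normal, so there $\omega=\kappa\,ds$. Along $\Gamma_t$ we have $\omega=|\omega|\,ds$ by \eqref{tan}. Stokes' theorem gives
\[
\int_{\Gamma_t}|\omega|+\int_{\pa M\cap D}\kappa-\int_{\pa U}\kappa=-\int_{D\setminus U}K .
\]
We conclude by the Gauss--Bonnet formula on $U$.
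\end{proof}

In what follows we may assume $\X(u)<\infty$. Set
\[
F=F(u)=1+2\pi\X(u)+\int_M|K|+\int_{\pa M}|\kappa| .
\]
By \eqref{gradP}, $|\omega||\nabla P|=2G^2$ and $|\nabla P|\le2\sqrt P\,G$. Thus \eqref{PH} and the coarea formula give, for regular $t$ and for every compact interval $I\subset(0,\infty)$,
\begin{equation}\label{en}
\int_{\Gamma_t}|\omega|\le F,\qquad\int_{\{P\in I\}}\big(G^2+|\nabla P|^2\big)\le C_IF .
\end{equation}
Moreover $|\nabla P|\le2t|\omega|$ on $\Gamma_t$. So the length of any part $\gamma$ of $\Gamma_t$ satisfies
\begin{equation}\label{len}
\ell(\gamma)^2\le2t\int_\gamma|\omega|\ \int_\gamma\frac1{|\nabla P|}.
\end{equation}

\section{Estimates for $\pa_\tau P$}\label{s3}

The next lemma is the basic estimate of the paper. It gains a factor $1/k$ for the derivative of $P$ along the level lines of $u$. We denote the unit tangent bundle by $SM$.

\begin{lemma}\label{key}
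Let $l\in\{0,1\}$ and let $\Phi\in C^1((0,\infty)\times SM)$ have compact support. There is $C=C(M,p,\Phi)$ such that, for every Lipschitz function $\phi$ on $M$,
\begin{equation}\label{keyeq}
\Big|\int_M\phi\,\Phi(P,n)\,\rho^{2l}\,\pa_\tau P\Big|\le\frac Ck\Big(F\|\phi\|_\infty+\sqrt F\,\|\nabla\phi\|_2\Big).
\end{equation}
\end{lemma}

\begin{proof}
By approximation we may take $\phi$ smooth. Let $\Phi$ be supported in $I\times SM$. By \eqref{tan}, $\pa_\tau P=|\nabla P|\langle n,\gamma'\rangle$ on $\Gamma_t$. By the coarea formula, the integral in \eqref{keyeq} equals
\[
\int_I\int_{\Gamma_t}\phi\,\Phi(t,n)\,\rho^{2l}\langle n,\gamma'\rangle\,ds\,dt .
\]
On $\Gamma_t$ we have $du/ds=k\rho\langle n,\gamma'\rangle$ and $\rho^2=t-\beta|u|^{p+1}>0$. Hence
\[
\rho^{2l}\langle n,\gamma'\rangle=\frac1k\frac d{ds}B_t(u),\qquad B_t(y)=\int_0^y\big(t-\beta|r|^{p+1}\big)^{l-\frac12}dr .
\]
The integrand has at worst an inverse square root singularity, so $B_t$ is bounded uniformly for $t\in I$.

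We integrate by parts along $\Gamma_t$. There are no boundary terms, because $B_t(u)=0$ on $\pa M$. Since $|\nabla_{\gamma'}n|=|\omega|$, the integral is bounded by
\[
\frac Ck\int_I\int_{\Gamma_t}\big(|\phi||\omega|+|\phi|+|\nabla\phi|\big)
\le\frac Ck\Big(F\|\phi\|_\infty+\int_{\{P\in I\}}|\nabla P|\big(|\phi|+|\nabla\phi|\big)\Big).
\]
Now use \eqref{en}, the Cauchy--Schwarz inequality and $F\ge1$.
\end{proof}

From here to the end of Section \ref{s5}, $p$ is fixed and we consider a sequence of solutions $(u_j,k_j)$ such that
\begin{equation}\label{small}
F(u_j)/k_j\to0 .
\end{equation}
In particular $k_j\to\infty$. We usually omit the index $j$. We write $\|f\|_*$ for the supremum of $|\int_Mf\phi|$ over real Lipschitz functions with $\|\phi\|_{H^1(M)}\le1$. No boundary condition is imposed on $\phi$.

\begin{lemma}\label{trunc}
Let $\e_j\to0$, and suppose that for all Lipschitz $\phi$
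\[
\Big|\int_Mf_j\phi\Big|\le\e_j\big(\|\phi\|_\infty+\|\nabla\phi\|_2\big)\qquad\text{and}\qquad\Big|\int_Mf_j\phi\Big|\le C\|\phi\|_{W^{1,1}} .
\]
Then $\|f_j\|_*\to0$.
\end{lemma}

\begin{proof}
Let $\|\phi\|_{H^1}\le1$ and let $\phi_R$ be its truncation at $\pm R$. The difference $\phi-\phi_R$ vanishes outside a set of area at most $R^{-2}$, so its $W^{1,1}$ norm is at most $2/R$. Hence $\|f_j\|_*\le\e_j(R+1)+2C/R$ for every $R$.
\end{proof}

For a smooth function $h$ with $h'\in C_c^\infty(0,\infty)$, define
\[
T^h=h(P)\,g-2h'(P)\rho^2\,\tau\otimes\tau .
\]
Since $\rho^2\le P$, this tensor is bounded uniformly in $j$. Since $u=0$ on $\pa M$,
\begin{equation}\label{bc}
T^h\nu=h(P)\nu\qquad\text{on }\pa M .
\end{equation}

\begin{lemma}\label{cons}
For every smooth vector field $Y$ on $M$ we have $\|\langle\dv T^h,Y\rangle\|_*\to0$.
\end{lemma}

\begin{proof}
By \eqref{stress}, $\dv T^h=-2h''(P)\rho^2(\pa_\tau P)\,\tau$. The first hypothesis of Lemma \ref{trunc} follows from Lemma \ref{key} and \eqref{small}. The second follows by integrating by parts, using the boundedness of $T^h$ and the trace inequality in $W^{1,1}$.
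\end{proof}

\section{A lower bound for $P$}\label{s4}

\begin{prop}\label{low}
There is $\eta\in(0,|M|)$, depending only on $M$, with the following property. If \eqref{small} holds and $|\{P_j<2\}|\le\eta$ for all $j$, then $|\{P_j<1\}|\to0$.
\end{prop}

\begin{proof}
Let $A$ be a Lipschitz field of $2\times2$ matrices on the flat torus $\R^2/\mathbb Z^2$, with rows $A_1,A_2$. By Parseval's identity,
\[
\int\det A=\sum_{\xi\in\mathbb Z^2}\det\big(\hat A_1(\xi),\overline{\hat A_2(\xi)}\big).
\]
For $\xi\neq0$, compute the determinant in an orthonormal basis containing $\xi/|\xi|$. Each of its two terms then has a factor $\hat A_b(\xi)\cdot\xi/|\xi|$ or its conjugate. Therefore
\begin{equation}\label{det}
\int\det A\le\|A\|_1^2+C\|A\|_2\sum_{b=1}^2\|\dv A_b\|_{H^{-1}} .
\end{equation}

For $i\ge0$ put $t_i=1+2^{-i}$ and $\alpha_i=\limsup_j|\{P_j<t_i\}|$. Choose $h$ nonincreasing, equal to $1$ on $[0,t_{i+1}]$ and to $0$ on $[t_i,\infty)$, with $|h'|\le C2^i$. Both eigenvalues of $T^h$ are at least $h(P)\ge0$, and
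\begin{equation}\label{size}
|T^h|\le C2^i\,\mathbf 1_{\{P<t_i\}} .
\end{equation}

Fix a finite atlas, with Fermi coordinates $\{x_2\ge0\}$ at the boundary, whose charts take values in $(-\frac12,\frac12)^2$. Fix cutoffs $\phi$, one compactly supported in each chart, with $\sum\phi^2\ge1$. In each chart let $A^{ab}=\phi\,(T^h)^{ab}$. In a boundary chart $A^{12}=0$ on $\{x_2=0\}$ by \eqref{bc}. There we extend $A^{11},A^{22}$ evenly and $A^{12}$ oddly in $x_2$. The extension is Lipschitz, and the divergence of each row is extended by even or odd reflection.

In the original chart,
\[
\det A\ge c\,\phi^2h(P)^2,\qquad\sum_a\pa_aA^{ab}=\phi\,(\dv T^h)^b+O(|T^h|).
\]
The term $\phi(\dv T^h)^b$, extended by reflection if necessary, tends to $0$ in $H^{-1}$ by Lemma \ref{cons}. We estimate the other term by \eqref{size} and the embedding $L^{4/3}\subset H^{-1}$. Apply \eqref{det}, sum over the charts and let $j\to\infty$. We obtain
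\[
\alpha_{i+1}\le C4^i\big(\alpha_i^2+\alpha_i^{1/2}\alpha_i^{3/4}\big)\le C_04^i\alpha_i^{5/4},
\]
where $C_0$ depends only on $M$. If $\alpha_0\le\eta$ and $C_0\eta^{1/4}\le4^{-4}$, then $\alpha_i\le4^{-4i}\eta$ by induction. Since $\{P<1\}\subset\{P<t_i\}$ for all $i$, the claim follows.
\end{proof}

If $(u,k)$ is a solution and $R>0$, then so is $(u/R,\,kR^{(p-1)/2})$. This rescaling divides $P$ by $R^{p+1}$ and does not change $F$. As $P>0$ almost everywhere, every solution can be rescaled so that
\begin{equation}\label{norm}
|\{P<2\}|\le\eta\le|\{P\le2\}| .
\end{equation}
We then call it \emph{normalized}. For $p=1$ the rescaling does not change $k$.

\section{The holomorphic limit}\label{s5}

In this section the solutions are normalized and satisfy \eqref{small}. Take an oriented isothermal chart $z=x_1+ix_2$ in the interior of $M$, with $g=\sigma^2|dz|^2$, and a compact subset $S$ of it. We write vectors as complex numbers, so that $n=\sigma^{-1}e^{i\theta}$. With $\pa=\pa_z$ and $\db=\pa_{\bar z}$,
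\begin{equation}\label{dP}
\db P=\frac\sigma2e^{i\theta}(\pa_nP+i\pa_\tau P),\qquad\pa P=\frac\sigma2e^{-i\theta}(\pa_nP-i\pa_\tau P).
\end{equation}

The angle $\theta$ changes abruptly across the crests of $u$. We therefore replace $e^{-2i\theta}$ by a smoother quantity, namely $q=Q_{11}-Q_{22}-2iQ_{12}$, where $Q_{ab}$ are the coordinate components of $Q$. The divergence of a trace-free symmetric covariant tensor is $\sigma^{-2}$ times its Euclidean divergence. Hence \eqref{divQ} and \eqref{Qn} give, on $S\cap\{P\in I\}$ for any compact interval $I\subset(0,\infty)$,
\begin{equation}\label{q}
\db q=-\beta\sigma^2\pa P+O(1/k),\qquad q=\sigma^2Pe^{-2i\theta}+O(G/k).
\end{equation}
Fix $L\ge2$ and put
\[
I=[\tfrac12,2L],\qquad I'=[\tfrac14,4L],\qquad\mathcal B=\Big\{x\in S:\ P\in I,\ \big|\sigma^{-2}|q|-P\big|\ge\tfrac12P\Big\}.
\]
Constants may depend on $L$ and $S$ unless we say otherwise.

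\begin{lemma}\label{bad}
For large $j$, the $1/k$-neighbourhood of $\mathcal B$ has area at most $CF/k^2$.
\end{lemma}

\begin{proof}
We claim that there is $\e_0>0$ such that, for large $j$, every $x\in\mathcal B$ satisfies
\begin{equation}\label{cost}
\int_{B\cap\{P\in I'\}}G^2\ge\e_0,\qquad\text{where }B=B(x,1/k).
\end{equation}
Then, by \eqref{en}, a maximal $2/k$-separated subset of $\mathcal B$ has at most $CF$ points, and the lemma follows.

Suppose that \eqref{cost} fails. By the coarea formula there is a regular $t\in(3L,4L)$ such that
\[
\int_{\Gamma_t\cap B}|\omega|\le C\e_0,\qquad\int_{\Gamma_t\cap B}\frac1{|\nabla P|}\le Ck^{-2}.
\]
Assume that a component $\gamma$ of $\Gamma_t\cap B$, of length $\ell$, meets $B(x,\frac1{2k})$. By \eqref{len},
\begin{equation}\label{ll}
\ell^2\le Ck^{-2}\int_\gamma|\omega|\le C\e_0k^{-2}.
\end{equation}
If $\e_0$ is small, $\gamma$ cannot reach $\pa B$. So it is a closed curve, and it bounds a disc of area at most $C\ell^2$. Modulo $2\pi$ and up to sign, $\int_\gamma\omega$ equals the integral of $K$ over this disc. Since $\int_\gamma\omega=\int_\gamma|\omega|\le C\e_0$, it follows that $\int_\gamma|\omega|\le C\ell^2$. Then \eqref{ll} gives $\ell^2\le Ck^{-2}\ell^2$, which is impossible for large $k$.

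Thus $\Gamma_t$ misses $B(x,\frac1{2k})$. As $P(x)\le2L$, we have $P<4L$ on this ball. Rescaled Schauder estimates give $|\nabla^iu|\le Ck^i$ for $i\le3$ on $B(x,\frac1{4k})$, so $P$ and $q$ are $Ck$-Lipschitz there. Consequently $P\in I'$ and $|\sigma^{-2}|q|-P|\ge\frac18$ on a ball $B(x,c/k)$. By \eqref{q}, $G\ge ck$ almost everywhere on that ball. The integral in \eqref{cost} is therefore at least a positive constant independent of $\e_0$. For small $\e_0$ this is a contradiction.
\end{proof}

Now consider
\[
v_j=\sigma^{-2}\min\{1,P_j^{-\mu}\}\,e^{2i\theta_j}.
\]
Under a change of chart, $v_j$ transforms like the square of a vector. So it defines a bounded section of the square of the holomorphic tangent bundle.

\begin{prop}\label{hol}
A subsequence of $(v_j)$ converges in $L^2(M)$ to a section $v\not\equiv0$ which is holomorphic in the interior of $M$.
\end{prop}

\begin{proof}
\emph{Step 1: an approximate conservation law.} Let $\psi=\min\{1,k\dist(\cdot,\mathcal B)\}$, with $\psi=1$ if $\mathcal B$ is empty. By Lemma \ref{bad},
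\begin{equation}\label{psi}
|\{\psi<1\}|\to0,\qquad\|\nabla\psi\|_1\le CF/k,\qquad\|\nabla\psi\|_2\le C\sqrt F .
\end{equation}
Choose $s\in C_c^\infty(\frac12,2L)$ with $s(t)=t^{-\mu}$ on $[1,L]$ and $|s|+t|s'|\le Ct^{-\mu}$, where $C$ does not depend on $L$. Put
\[
b=\frac13\Big(s+\frac{ts'}\mu\Big),\qquad a=s-b .
\]
Then $a=t^{-\mu}$ and $b=0$ on $[1,L]$, and
\begin{equation}\label{ode}
a'+b'+\mu\,\frac{a-2b}t=0 .
\end{equation}
On $S$ define
\[
V=\psi\,\frac{a(P)P}q,\qquad W=\psi\,\frac{b(P)\,\bar q^{\,2}}{P^2},
\]
with the value $0$ where $\psi=0$ or $P\notin I$. Elsewhere $\frac12P\le\sigma^{-2}|q|\le\frac32P$. So $V$ and $W$ are Lipschitz, and they are bounded uniformly in $j$.

The only derivative of $q$ that appears in $\db V$ and $\pa W$ is $\db q$ or its conjugate. We use both formulas in \eqref{q} and the bound $|\nabla P|\le CG$ to find
\begin{align*}
\sigma^2\db V&=\psi\Big[\Big(a'+\frac aP\Big)e^{2i\theta}\db P+\frac{\beta a}Pe^{4i\theta}\pa P\Big]+\mathcal R_1,\\
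\sigma^{-4}\pa W&=\psi\Big[-\frac{2\beta b}Pe^{2i\theta}\db P+\Big(b'-\frac{2b}P\Big)e^{4i\theta}\pa P\Big]+\mathcal R_2,
\end{align*}
where $a,b$ are evaluated at $P$ and
\[
|\mathcal R_1|+|\mathcal R_2|\le C\,\mathbf 1_{\{P\in I\}}\Big(|\nabla\psi|+\frac{1+G^2}k\Big).
\]
By \eqref{en} and \eqref{psi}, the remainders have $L^1$ norm at most $CF/k$. Add the two identities and insert \eqref{dP}. The coefficient of $\pa_nP$ vanishes by \eqref{ode}, and we are left with
\begin{equation}\label{ent}
\sigma^2\db V+\sigma^{-4}\pa W=i\psi\,\sigma e^{3i\theta}\Big(a'+\frac{a-2\beta b}P\Big)\pa_\tau P+\mathcal R_1+\mathcal R_2 .
\end{equation}

Let $\phi_0$ be smooth and supported in the interior of $S$, and let $f_j$ be $\phi_0$ times \eqref{ent}. Apply Lemma \ref{key} with $l=0$ and test function $\psi\phi$. Together with \eqref{psi}, it gives
\[
\Big|\int_Mf_j\phi\Big|\le\frac{CF}k\big(\|\phi\|_\infty+\|\nabla\phi\|_2\big).
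\]
The left side of \eqref{ent} gives $|\int_Mf_j\phi|\le C\|\phi\|_{W^{1,1}}$. By Lemma \ref{trunc}, $f_j\to0$ in $H^{-1}$.

\emph{Step 2: removal of the cutoffs.} By \eqref{q}, \eqref{en} and \eqref{psi},
\[
V-\sigma^{-2}a(P)e^{2i\theta}\to0\quad\text{in }L^2(S).
\]
Also $|W|\le C|b(P)|$. The functions $b(P)$ and $a(P)-\min\{1,P^{-\mu}\}$ are bounded, vanish where $1\le P\le L$, and are $O(L^{-\mu})$ where $P>L$. By Proposition \ref{low}, $|\{P<1\}|\to0$. Hence
\[
\limsup_j\big(\|v_j-V\|_{L^2(S)}+\|W\|_{L^2(S)}\big)\le CL^{-\mu},
\]
with $C$ independent of $L$. By Step 1, $\limsup_j\|\phi_0\db v_j\|_{H^{-1}}\le CL^{-\mu}$, again with $C$ independent of $L$. As $v_j$ does not depend on $L$, we conclude that $\phi_0\db v_j\to0$ in $H^{-1}$.

\emph{Step 3: compactness.} The sequences $\phi_0v_j$ and $\db(\phi_0v_j)=\phi_0\db v_j+v_j\db\phi_0$ are both precompact in $H^{-1}(\R^2)$. By the ellipticity of $\db$, the sequence $\phi_0v_j$ is precompact in $L^2$. A diagonal argument and the uniform bound on $v_j$ give a limit $v$ in $L^2(M)$, with $\db v=0$ in the interior. Finally $\int_M\min\{1,P_j^{-\mu}\}\ge\eta/4$ by \eqref{norm}, so $v\not\equiv0$.
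\end{proof}

\section{Proofs of the main theorems}\label{s6}

Both theorems follow from the next proposition.

\begin{prop}\label{rig}
Let $p\ge1$ and suppose that $M$ is not rotationally symmetric. There is $c>0$ such that every normalized solution satisfies $F(u)\ge ck$.
\end{prop}

\begin{proof}
Otherwise there is a normalized sequence satisfying \eqref{small}. Let $v$ be given by Proposition \ref{hol}. Its interior zeros are isolated. Away from them we can write locally
\[
v=\zeta^2,\qquad\zeta=P_*^{-\mu/2}n_*,\qquad\tau_*=Jn_*,
\]
where $P_*\ge1$ is smooth and $n_*$ is a smooth unit field, determined up to sign. By Propositions \ref{low} and \ref{hol}, $P_j\to P_*$ and $\tau_j\otimes\tau_j\to\tau_*\otimes\tau_*$ in measure. We show that $J\zeta$ is a Killing field on $M$ tangent to $\pa M$.

\emph{Step 1: the limit of $T^h$.} Let $h\in C_c^\infty(0,\infty)$ and let $\phi$ be smooth. Test \eqref{eq} with $\phi\,h'(P)u$. By \eqref{en},
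\[
\int_M\phi\,h'(P)\big(\rho^2-|u|^{p+1}\big)=-\frac1{k^2}\int_Mu\,\big\langle\nabla u,\nabla(\phi\,h'(P))\big\rangle=O(\sqrt F/k).
\]
Since $\beta(\rho^2-|u|^{p+1})=\mu\rho^2-P$, the bounded sequence $h'(P)(\mu\rho^2-P)$ tends weakly to $0$ in $L^2$. Therefore $T^h$ converges weakly to
\[
T_*^h=h(P_*)\,g-\frac2\mu P_*h'(P_*)\,\tau_*\otimes\tau_* .
\]
By Lemma \ref{cons} and \eqref{bc}, for every smooth vector field $Y$,
\begin{equation}\label{lim}
\int_M\langle T_*^h,\nabla Y\rangle=\lim_j\int_{\pa M}h(P_j)\langle Y,\nu\rangle .
\end{equation}

\emph{Step 2: the Killing equation.} At interior points where $v\ne0$, \eqref{lim} gives
\[
h'(P_*)\Big[\nabla P_*-\frac2\mu\dv(P_*\tau_*\otimes\tau_*)\Big]-\frac2\mu h''(P_*)P_*(\pa_{\tau_*}P_*)\,\tau_*=0 .
\]
Since $h$ is arbitrary,
\[
\pa_{\tau_*}P_*=0,\qquad\nabla P_*=\frac2\mu P_*\big(\nabla_{\tau_*}\tau_*+(\dv\tau_*)\tau_*\big).
\]
Write $\nabla_{\tau_*}n_*=H\tau_*$. The $\tau_*$-component of the second equation says that $\dv\tau_*=0$, that is, $\nabla_{n_*}n_*=0$. Its $n_*$-component says that $\pa_{n_*}P_*=-\frac2\mu HP_*$. With $w=HP_*^{-\mu/2}$, we obtain the first of the equations
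\begin{equation}\label{kil}
\nabla_Y\zeta=wY\quad\text{for all }Y,\qquad\nabla w=-K\zeta .
\end{equation}
The second follows from the first by the Ricci identity. In particular $\nabla(J\zeta)=wJ$ is skew, so $J\zeta$ is a local Killing field.

\emph{Step 3: extension.} Along any curve, \eqref{kil} is a linear system of ordinary differential equations for $(\zeta,w)$, with bounded coefficients. So $|\zeta|+|w|$ stays between two positive constants along a segment ending at an interior zero of $v$. If this zero has order $d$ and lies at $z=0$, then $|w|=|\nabla|\zeta||$ is comparable to $|z|^{d/2-1}$. Hence $d=2$, and $\zeta$ extends holomorphically across the zero.

Integrating \eqref{kil} along geodesics normal to $\pa M$, we see that $\zeta$ also extends smoothly to the boundary. Its zeros there are isolated too, because $w\neq0$ at a zero.

\emph{Step 4: the boundary condition.} Near a boundary point where $\zeta\ne0$, the tensor $T_*^h$ is smooth and divergence free. In \eqref{lim} take $h\ge0$, and take $Y$ supported near this point and equal on $\pa M$ to a nonnegative multiple of $\nu$. The right side is nonnegative, so at this point
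\[
T_*^h(\nu,\nu)=h(P_*)-\frac2\mu P_*h'(P_*)\langle\tau_*,\nu\rangle^2\ge0 .
\]
We may prescribe $h(P_*)=1$ and take $h'(P_*)$ arbitrarily large. Thus $\langle\tau_*,\nu\rangle=0$, and $J\zeta$ is tangent to $\pa M$.

\emph{Step 5: the sign.} The germs of $\pm\zeta$ form a two-sheeted covering $\widetilde M\to M$. On $\widetilde M$ the field $J\zeta$ is a Killing field tangent to the boundary, so it has no boundary zeros. By \eqref{chi}, $\chi(M)\ge0$. Hence $M$ is a sphere, a disc, an annulus or a torus.

The covering is trivial in each case. The sphere and the disc are simply connected. On an annulus, a boundary circle generates the fundamental group, and along it we can choose $\zeta$ pointing outward. A torus is conformally a quotient of $\mathbb C$ by a lattice, and in that coordinate $v$ is constant.

So $J\zeta$ is defined on all of $M$, and $M$ is rotationally symmetric. This is a contradiction.
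\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
For $p=1$, normalization changes neither $k$ nor $\X(u)$. By Proposition \ref{rig}, $2\pi\X(u)+C\ge c\sqrt\lambda$, which is the first inequality in \eqref{main}. The second follows, with a smaller $c$, because $N(u)\ge\max\{1,\X(u)\}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Let $u$ be a solution with $k=1$ and $\X(u)\le N_0$, so that $F\le F_0=F_0(M,N_0)$. If $u/R$ is normalized, Proposition \ref{rig} gives $cR^{(p-1)/2}\le F_0$. Hence there is $t_0=t_0(M,p,N_0)$ such that the function $P$ of $u$ itself satisfies
\begin{equation}\label{t0}
|\{P\le t_0\}|\ge\eta .
\end{equation}

Let $\delta>0$ be small, depending only on $M$ and $p$. By \eqref{len}, \eqref{en} and the coarea formula,
\[
\int_0^\infty\ell(\Gamma_t)^2\,\frac{dt}t\le2F_0|M| .
\]
So there is a regular $t\in(t_0,t_1)$ with $\ell(\Gamma_t)\le\delta$, where $t_1=t_0\exp(3F_0|M|/\delta^2)$.

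Each component $\gamma$ of $\Gamma_t$ cuts off a closed disc of diameter at most $C\ell(\gamma)$, bounded by $\gamma$ and possibly by a short arc of $\pa M$. These discs are nested or disjoint. Let $D_i$ be the maximal ones, and let $\ell_i$ be the lengths of the corresponding components. The total area of the $D_i$ is at most $C\delta^2<\eta$. Their complement is connected and does not meet $\Gamma_t$. By \eqref{t0}, it follows that $P<t$ outside $\bigcup D_i$.

On each $D_i$ we use a Pohozaev identity. By \eqref{stress}, the tensor $T=Pg-2\rho^2\tau\otimes\tau$ is divergence free. It satisfies $|T|\le CP$ and $\tr T=2\beta|u|^{p+1}$, and $T\nu=P\nu$ on $\pa M$. In a chart containing $D_i$, taken from the atlas of Section \ref{s4}, let $Y(x)=x-y_i$. Here $y_i\in D_i$ is chosen on $\pa M$ if $D_i$ meets $\pa M$. Then $\nabla Y=\mathrm{Id}+O(\delta)$ on $D_i$, and $Y$ is tangent to $D_i\cap\pa M$. Integrating $\dv(TY)$ and $\dv(u\nabla u)$ over $D_i$, we get
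\[
2\beta\int_{D_i}|u|^{p+1}\le C\delta\int_{D_i}P+Ct_1\ell_i,\qquad
\int_{D_i}|\nabla u|^2\le\int_{D_i}|u|^{p+1}+C(t_1)\ell_i .
\]
For small $\delta$ these inequalities give $\int_{D_i}P\le C(t_1)\ell_i$. Summing over $i$, we find $\int_MP\le C(M,p,N_0)$.

Thus $u$ is bounded in $H^1$, and hence in every $L^r$ with $r<\infty$. Elliptic estimates then bound $\|u\|_\infty$.
\end{proof}

\section{Examples and sharpness of the main theorems}\label{s7}

\begin{ese}\label{ex1}
\emph{Every noncircular ellipse has eigenfunctions with $\lambda\to\infty$ and $N(u)\le C\sqrt\lambda$.}

After a similarity, the upper half of the ellipse is given by $z=\cosh(\xi+i\vartheta)$ with $0<\xi<\xi_0$ and $0<\vartheta<\pi$. The odd extension of $u=R(\xi)\Theta(\vartheta)$ is an eigenfunction if
\[
R''+(\lambda\cosh^2\xi-a)R=0,\qquad\Theta''+(a-\lambda\cos^2\vartheta)\Theta=0,
\]
and $R$ and $\Theta$ vanish at the endpoints of their intervals.

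For each $\lambda$, let $a(\lambda)$ be the value for which the first problem has a positive solution. It is continuous in $\lambda$, and $a(\lambda)/\lambda\to\cosh^2\xi_0>1$. So for large $\lambda$ the coefficient in the second equation lies between $c\lambda$ and $C\lambda$. By Sturm's theory the second problem is solvable for an unbounded set of $\lambda$, and $\Theta$ then has $O(\sqrt\lambda)$ critical points. The function $R$ is first convex and then concave, so it has one critical point. There is no interior extremum on the major axis, where $u=0$. This proves the claim.
\end{ese}

\begin{ese}\label{ex2}
\emph{Every rotationally symmetric $M$ has eigenfunctions with $\lambda\to\infty$ and $\X(u)\le2$.}

Indeed, the isometry group contains a circle, and the Laplacian restricted to invariant functions has unbounded spectrum. If $u$ is invariant, so is $\{|u|\ge m\}$. By Theorem A, the Euler characteristic of this set is the number of fixed points it contains, which is at most $\chi(M)\le2$.
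\end{ese}

\begin{rem}
Example \ref{ex2} shows that $\X(u)$ alone cannot decide \eqref{Q} on rotationally symmetric surfaces. In that class the answer is positive for the flat disc and negative for the torus of \cite{JN}. We do not settle it for spheres of revolution, including the round one, or for concentric annuli. Note also that the constant $c$ in Theorem \ref{T1} comes from a compactness argument and is not explicit.
\end{rem}

\end{document}
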